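\documentclass{amsart}

\usepackage{amsmath,amssymb,combelow}

\makeatletter
\@addtoreset{equation}{section}
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}

\def\BF{{\mathbb{F}}}
\def\BK{{\mathbb{K}}}
\def\BN{{\mathbb{N}}}
\def\BQ{{\mathbb{Q}}}
\def\BZ{{\mathbb{Z}}}
\def\CA{{\mathcal{A}}}
\def\CB{{\mathcal{B}}}
\def\CH{{\mathcal{H}}}
\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CR{{\mathcal{R}}}
\def\ba{{\boldsymbol{a}}}
\def\bk{{\boldsymbol{k}}}
\def\bm{{\boldsymbol{m}}}
\def\bn{{\boldsymbol{n}}}
\def\bu{{\boldsymbol{u}}}
\def\bv{{\boldsymbol{v}}}
\def\bw{{\boldsymbol{w}}}
\def\sA{{\mathsf{A}}}
\def\sG{{\mathsf{G}}}
\def\sM{{\mathsf{M}}}
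\def\sQ{{\mathsf{Q}}}
\def\sR{{\mathsf{R}}}
\def\sU{{\mathsf{U}}}
\def\sV{{\mathsf{V}}}
\def\se{{\mathsf{e}}}
\def\sff{{\mathsf{f}}}
\def\one{{\mathbf{1}}}
\def\vac{{|0\rangle}}
\def\hH{{\widehat{H}}}
\def\hG{{\widehat{\Gamma}}}
\def\tQ{{\widetilde{Q}}}
\def\tzeta{{\widetilde{\zeta}}}
\def\Sym{\mathrm{Sym}}
\def\Stab{\mathrm{Stab}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\ch{\mathrm{ch}}
\def\loc{\mathrm{loc}}

\begin{document}

\title{Shuffle algebras for quivers and Frobenius structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the quantum connection of the Nakajima varieties of any quiver has an overconvergent Frobenius structure, whose constant term is the $p$-adic Gamma class. The same holds for the quantum difference equation built from the $R$-matrices of slope subalgebras, and the two equations are $p$-adically gauge equivalent. The proofs realize both equations as twisted traces on shuffle algebras.
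\end{abstract}

\section{Introduction}

Let $Q$ be a quiver with vertex set $I$, possibly with loops and multiple edges, and let $X = \CN_{\bv,\bw}$ be one of its Nakajima varieties. Negu\cb t \cite{N} factored the universal $R$-matrix of the double shuffle algebra $\CA$ of $Q$ into the $R$-matrices $\CR'_{\bm}$ of the slope subalgebras $\CB_{\bm}$. These factors are the building blocks of the quantum difference equation of $X$ (\cite{OS,Z1,Z2}), whose cohomological counterpart is the quantum connection (\cite{MO}). We will use shuffle algebras to determine the $p$-adic structure of both equations. Throughout, $p$ is an odd prime. \\

\noindent The equivariant cohomology $H = H_T^*(X,\BQ)$ is free over the ring $\BQ[\ba]$ of equivariant parameters. For $\lambda \in \BZ^I$, put $c_\lambda = \sum_i \lambda_i c_1(V_i)$, where the $V_i$ are the tautological bundles. The \textbf{quantum connection}, in the variables $y = (y_i)_{i \in I}$, is:
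\begin{equation}
\label{eqn:connection}
\nabla_\lambda = \partial_\lambda - \sQ_\lambda(y), \qquad \sQ_\lambda(y) = c_\lambda + \sum_{0 < \alpha \leq \bv} (\lambda \cdot \alpha) \frac {y^\alpha}{1-y^\alpha} C_\alpha
\end{equation}
where $\partial_\lambda y^\alpha = (\lambda \cdot \alpha) y^\alpha$ and the $C_\alpha$ are the Casimir operators of Theorem \ref{thm:mo}. Up to the signs of the $y_i$ and an additive scalar, $\sQ_\lambda$ is quantum multiplication by $c_\lambda$. Let $\hH$ be the completion of $H \otimes \BQ_p$ by degree. The fundamental solution is the unique series $\Psi(y) \in \End(\hH)[[y]]$ such that:
\begin{equation}
\label{eqn:psi}
\Psi(0) = 1, \qquad (\partial_\lambda - c_\lambda) \circ \Psi = \Psi \circ \nabla_\lambda
\end{equation}
Let $\varphi$ multiply $H_T^{2k}(X)$ by $p^k$, so that $\varphi(\ba) = p \ba$. The \textbf{$p$-adic Gamma class} is $\hG_p = \prod_\delta \Gamma_p(p\delta) \in \hH$, where $\Gamma_p$ is Morita's function and $\delta$ runs over the Chern roots of $TX$. The $\varphi$-semilinear operator:
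\begin{equation}
\label{eqn:u}
\sU(y) = \Psi(y^p)^{-1} \circ \hG_p \circ \varphi \circ \Psi(y)
\end{equation}
intertwines $\nabla_\lambda$ with its Frobenius pull-back $\partial_\lambda - p\sQ_\lambda(y^p)$. A priori, it is only a formal series in $\ba$ and $y$. Set $D = \prod_{0 < \alpha \leq \bv} (1-y^\alpha)$, and consider the ring:
\begin{equation}
\label{eqn:ring}
\sR^\circ = \left\{ \sum_{k \geq 0} p^k P_k(\ba,y,D^{-1}) \ \Big| \ P_k \text{ polynomials over } \BZ_p, \ \deg P_k = O(k) \right\}
\end{equation}
inside $\BZ_p[[\ba,y]]$. The elements of $\sR = \sR^\circ[1/p]$ are called \textbf{overconvergent}. \\

\begin{theorem}
\label{thm:1}

For all $Q$, $\bv$, $\bw$ and all odd $p$, the matrix of $\sU(y)$ in a homogeneous basis of $H$ is an invertible matrix over $\sR$. In other words, the quantum connection has an overconvergent Frobenius structure with constant term $\hG_p \circ \varphi$. \\

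\end{theorem}

\noindent Thus, once a fixed power of $p$ is cleared, the series \eqref{eqn:u} is congruent modulo $p^k$ to a rational function of degree $O(k)$, with poles only along $D = 0$. For the Jordan quiver, this applies to the connection of \cite{OP} on the Hilbert scheme of points in $\mathbb{C}^2$. \\

\noindent In $K$-theory, the connection is replaced by the difference equation \eqref{eqn:qde}, which shifts $y$ by a step $s$ and is written in terms of the tensors $\CR'_{\bm}$. Let $\Psi_s(y)$ be its fundamental solution. Let $\ch_s$ be the Chern character, normalized to send a line bundle $L$ to $s^{-c_1(L)}$. Let $\sR_{\loc}$ be obtained from $\sR$ by inverting the non-zero elements which do not depend on $y$. \\

\begin{theorem}
\label{thm:2}

Let $1 \neq s \in 1+p^2\BZ_p$. There is an invertible matrix $\sV_s(y)$ over $\sR_{\loc}$ such that:
\begin{equation}
\label{eqn:comparison}
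\ch_s \circ \Psi_s(y) = \Upsilon_s^{-1} \circ \Psi(y) \circ \sV_s(y)
\end{equation}
where $\Upsilon_s$ is the class \eqref{eqn:upsilon}. Moreover, if we identify $K$-theory with cohomology by $\ch_{s^p}$ and let $\hG_{p,s}$ be the Koblitz Gamma class \eqref{eqn:koblitz}, then:
\begin{equation}
\label{eqn:u s}
\sU_s(y) = \Psi_{s^p}(y^p)^{-1} \circ \hG_{p,s} \circ \Psi_s(y)
\end{equation}
is an invertible matrix over $\sR_{\loc}$. \\

\end{theorem}

\noindent Formula \eqref{eqn:comparison} says that the ordered product of slope operators in \eqref{eqn:qde} is, up to an overconvergent gauge transformation, the parallel transport of $\nabla$ between $y$ and $s^\lambda y$. Formula \eqref{eqn:u s} is a Frobenius structure for the map $(y,s) \mapsto (y^p,s^p)$. \\

\noindent Frobenius structures go back to Dwork \cite{D}, and their constant terms for hypergeometric equations are products of values of $\Gamma_p$ (see \cite{Ke}). Smirnov \cite{S} constructed the Frobenius structure of the quantum difference and differential equations of $T^*\mathbb{P}^n$, and proposed that it exists for other Nakajima varieties. For a related cancellation of poles at roots of unity, see \cite{KS}. Bai--Pomerleano--Seidel \cite{BPS} conjectured the analogue of Theorem \ref{thm:1} for monotone symplectic manifolds, and proved it for toric Fano varieties and Grassmannians. Certain Calabi--Yau families are treated in \cite{BV}. As far as we know, Theorems \ref{thm:1} and \ref{thm:2} are the first such results for general quiver varieties, whose equations are not classical hypergeometric ones. \\

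\noindent The idea of the proof is that $\Psi$ and $\Psi_s$ are twisted traces on bimodules for shuffle algebras. In this language, the Frobenius map sorts the variables by residue classes modulo $p$, which is Dwork's method. Several other ingredients have predecessors. Twisted traces on quantized Coulomb branches are related to quantum connections in \cite{KMP,DKK}. The sections $\sigma$ and $\sigma_{\bm}$ below are the nonabelian stable envelopes of \cite{AO,BD}. The principle that $p$-adic difference equations with step close to $1$ are flows of differential equations is due to \cite{AD,Pu}. \\

\noindent Section \ref{sec:traces} constructs the twisted trace, and Section \ref{sec:frobenius} the Frobenius map. In Section \ref{sec:connection} we identify the trace with $\Psi$ and prove Theorem \ref{thm:1}. In Section \ref{sec:slope} we turn to slope subalgebras and prove Theorem \ref{thm:2}. \\

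\section{Twisted traces on the shuffle algebra}
\label{sec:traces}

\subsection{}

Let $\tQ$ be the quiver obtained from $Q$ by adding a vertex $\infty$ and $w_i$ edges $\infty \rightarrow i$ for each $i \in I$. Let $N$ be the space of $(\bv,1)$-dimensional representations of the double of $\tQ$, and let $N^s \subset N$ consist of those generated by the line $V_\infty$. With $G_{\bv} = \prod_{i \in I} GL(V_i)$ and $\mu$ the moment map, we have:
$$
X = (\mu^{-1}(0) \cap N^s)/G_{\bv} \stackrel{\iota}\hookrightarrow Y = N^s/G_{\bv}
$$
The torus $T$ acts with weight $1/t_e$ on the map attached to an edge $e$ of $\tQ$, and with weight $t_e/q$ on the opposite map. The additive versions of $(q,t_e)$ are $\ba = (\hbar,\tau_e)$. Let $\BK$ be the ring obtained from $\BQ[\ba]$ by inverting all non-zero homogeneous elements, and put $H_{\bw} = \bigoplus_{\bv} H_T^*(\CN_{\bv,\bw}) \otimes \BK$. \\

\noindent Let $x_1,\dots,x_n$ be the Chern roots of $\bigoplus_{i \in I} V_i$. Each index $a$ has a color $i_a \in I$, and we add an index $\infty$, of color $\infty$, with $x_\infty = 0$. The polarization:
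$$
T^{1/2} = \sum_{e = \overrightarrow{ij}} \frac {\Hom(V_i,V_j)}{t_e} - \sum_{i \in I} \End(V_i)
$$
has Chern roots $\ell$, which come with signs $\varepsilon_\ell$. They are $\ell = x_b-x_a-\tau_e$ with $\varepsilon_\ell = 1$, for every edge $e$ from $i_a$ to $i_b$, and $\ell = x_b-x_a$ with $\varepsilon_\ell = -1$, whenever $i_a = i_b \in I$. In both cases we write $\ell : a \rightarrow b$. The Chern roots of $TX$ are the forms $\ell$ and $-\ell-\hbar$, with the same signs. \\

\subsection{}

For $a \neq b$, and for a total order $\prec$ on $\{1,\dots,n,\infty\}$, define:
\begin{equation}
\label{eqn:xi}
\xi_{ab} = \prod_{\ell : a \rightarrow b} \ell^{\varepsilon_\ell} \prod_{\ell : b \rightarrow a} (\ell+\hbar)^{\varepsilon_\ell}, \qquad \xi_\prec = \prod_{a \prec b} \xi_{ab}
\end{equation}
A \textbf{word} is an expression $g \xi_\prec$, where the coefficient $g$ is a polynomial (or, later, a power series) in $x$ and $\ba$. Let $\Sym$ denote the sum over color-preserving permutations of the variables. Let $\CM$ be the $\BK$-span of the symmetrized polynomial words, for all $\bv$. Without the index $\infty$, the same construction gives the \textbf{shuffle algebra} $\CH$, whose product $*$ concatenates words. Concatenation also makes $\CM$ into an $\CH$-bimodule, generated by the word $\one$ with $n = 0$. We write $\CH_{>0}$ for the span of the non-empty words. \\

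\noindent A word represents a Hall product of classes of dimension one in the preprojective cohomological Hall algebra of $\tQ$ (\cite{YZ}), with signs fixed by the polarization. We may restrict this product to the stable locus. Hence every polynomial word $f$ determines a class $r(f) \in H$, such that:
\begin{equation}
\label{eqn:r}
\iota_* r(f) = \left( \Sym f \cdot \prod_{i_a = i_b \in I} (x_b-x_a-\hbar) \right) \Big|_Y
\end{equation}
The expression in brackets is a polynomial. Formula \eqref{eqn:r} characterizes $r(f)$, since $\iota_*$ is injective by Kirwan surjectivity (\cite{MN}) and Poincar\'e duality. The map $r$ preserves degrees and is linear over symmetric polynomials. So it extends to words with coefficients in $\BQ_p[[x,\ba]]$, with values in $\hH$. We have:
\begin{equation}
\label{eqn:vanishing}
r(g\xi_\prec) = 0 \qquad \text{unless } \infty \text{ is the last index of } \prec
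\end{equation}
because otherwise the Hall product is supported on representations in which $V_\infty$ lies in a proper subrepresentation. \\

\noindent After localization, the Hall algebra of any quiver is generated in dimension one (\cite{N3}). Therefore $r : \CM \rightarrow H_{\bw}$ is surjective. Left multiplication by $\CH$ descends to the usual action on $H_{\bw}$, which is generated by the vacuum $\vac = r(\one)$. \\

\subsection{}

For $j \in \BZ$, let $(\ell)_j$ be the rational function $\Gamma(\ell+j)/\Gamma(\ell)$. For $d \in \BZ^n$, set $d_\infty = 0$ and define:
\begin{equation}
\label{eqn:t}
T_d f = f(x-d) \prod_{\ell : a \rightarrow b} \phi_{d_a-d_b}(\ell)^{\varepsilon_\ell}, \qquad \phi_j(\ell) = \frac {(\ell)_j}{(\ell+\hbar+1)_j}
\end{equation}
Since $\ell(x-d) = \ell+d_a-d_b$, we have $T_d T_{d'} = T_{d+d'}$. We write $1_\Sigma \in \BZ^n$ for the indicator vector of $\Sigma \subset \{1,\dots,n\}$. \\

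\begin{lemma}
\label{lem:translate}

Let $\prec_d$ list the indices by decreasing value of $d$, with ties broken by $\prec$. Then:
$$
T_d(g \xi_\prec) = g(x-d) \cdot u \cdot \xi_{\prec_d}
$$
where $u$ is a product of factors $(\ell+j)^{\pm 1}$ and $(\ell+\hbar+j)^{\pm 1}$, with $0 < |j| \leq \max |d_a-d_b|$. If $d = 1_\Sigma$ and $\Sigma$ is a final segment of $\prec$, then $u = 1$. \\

\end{lemma}

\begin{proof} Take $\ell : a \rightarrow b$ with $a \neq b$, and let $j = d_a-d_b$. If $a \prec b$, then $\ell$ contributes to $T_d\xi_\prec$ the $\varepsilon_\ell$-th power of:
$$
(\ell+j)\phi_j(\ell) = \frac {(\ell)_{j+1}}{(\ell+\hbar+1)_j}
$$
Up to factors of the stated form, this is $\ell$ for $j \geq 0$ and $\ell+\hbar$ for $j < 0$. If $b \prec a$, we obtain instead $(\ell)_j/(\ell+\hbar+1)_{j-1}$, which up to such factors is $\ell$ for $j>0$ and $\ell+\hbar$ for $j \leq 0$. There are no extra factors if $j \in \{0,-1\}$ in the first case, or if $j \in \{0,1\}$ in the second. This proves the last sentence.

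\end{proof}

\subsection{}

The factor $u$ is a unit in $\BQ[[x,\ba]]$, so $r(T_df)$ is defined for any word $f$. With $y^d = \prod_a y_{i_a}^{d_a}$, we define the \textbf{twisted trace}:
\begin{equation}
\label{eqn:z}
Z(f) = \sum_{d \in \BZ^n} y^d \, r(T_d f) \in \hH[[y]]
\end{equation}
By \eqref{eqn:vanishing}, only $d \in \BN^n$ contribute. So $Z(f)$ is a power series which only depends on $\Sym f$, and its constant term is $r(f)$. Clearly, $Z(f) = y^d Z(T_df)$. The last sentence of Lemma \ref{lem:translate} thus gives:
\begin{equation}
\label{eqn:trace}
Z(F*E) = y^{\bk} Z\left(E(x-1) * F\right)
\end{equation}
for all $F \in \CM$ and all $E \in \CH$ of dimension $\bk$. Let $x_\lambda = \sum_a \lambda_{i_a} x_a$. Multiplication by $x_\lambda$ is a derivation for the product $*$, and \eqref{eqn:z} shows that:
\begin{equation}
\label{eqn:derivative}
Z(x_\lambda F) = (c_\lambda - \partial_\lambda) Z(F)
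\end{equation}
The following Proposition is the source of all our $p$-adic estimates. \\

\begin{proposition}
\label{prop:reduction}

There exist $N_0$ and $N_1$ with the following property. For any order $\prec$ and any $g \in \BZ[x,\ba]$ of degree $\leq N$, we have:
$$
Z(g\xi_\prec) = \sum_{|m| < N_0} P_m(\ba,y,D^{-1}) \cdot Z(x^m \xi_\prec)
$$
for certain polynomials $P_m$ over $\BZ$ of degree $\leq N_1 N$. \\

\end{proposition}

\begin{proof} The ratio $\xi_{ab}/\xi_{ba}$ is a product of factors $(\ell/(\ell+\hbar))^{\pm 1}$. So it equals $L_{ab}/L_{ba}$, where $L_{ab}$ and $L_{ba}$ are products of linear forms with the same top-degree part in $x$, namely $\pm (x_a-x_b)^{m_{ab}}$ for some $m_{ab} \geq 0$. Take a non-empty set $\Sigma \subset \{1,\dots,n\}$. In the products below, $a \in \Sigma$ and $b \notin \Sigma$ (we allow $b = \infty$). Moving $\Sigma$ to the end, respectively the front, of $\prec$ gives orders $\prec'$ and $\prec''$ with:
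$$
\xi_{\prec'} = \xi_\prec \prod_{a \prec b} \frac {L_{ba}}{L_{ab}}, \qquad \xi_{\prec''} = \xi_\prec \prod_{b \prec a} \frac {L_{ab}}{L_{ba}}
$$
By Lemma \ref{lem:translate}, $Z(g\xi_{\prec'}) = y^{1_\Sigma} Z(g(x-1_\Sigma)\xi_{\prec''})$. Let us apply this to:
$$
g = g_0 \prod_{a \prec b} L_{ab}(x) \prod_{b \prec a} L_{ba}(x+1_\Sigma)
$$
with $g_0 \in \BZ[x]$ homogeneous. Then both words are polynomial multiples of $\xi_\prec$, and their coefficients have the same top-degree part $\pm g_0 \Pi_\Sigma$ in $x$, where $\Pi_\Sigma = \prod (x_a-x_b)^{m_{ab}}$. Therefore:
\begin{equation}
\label{eqn:step}
(1-y^{1_\Sigma}) Z(g_0 \Pi_\Sigma \xi_\prec) = Z(g_1\xi_\prec) + y^{1_\Sigma} Z(g_2\xi_\prec)
\end{equation}
Here $g_1,g_2 \in \BZ[x,\ba]$ have smaller degree in $x$ than $g_0\Pi_\Sigma$, and no larger total degree. \\

\noindent Over any field, the only common zero of the $\Pi_\Sigma$ is $x = 0$. Indeed, if $x \neq 0$, then $\Pi_\Sigma(x) \neq 0$ for $\Sigma = \{a \,|\, x_a \neq 0\}$. Hence the $\Pi_\Sigma$ generate an ideal of $\BZ[x]$ which contains all monomials of degree at least some $N_0$ (ideals of this shape were studied in \cite{PS}). Thus \eqref{eqn:step} lowers the degree of any such monomial, at the cost of a factor $1/(1-y^{1_\Sigma})$ or $y^{1_\Sigma}/(1-y^{1_\Sigma})$. These factors have bounded degree in $y$ and $D^{-1}$, and at most $N$ steps are needed.

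\end{proof}

\section{The Frobenius map}
\label{sec:frobenius}

\subsection{}

Define $\sA^\circ$ as in \eqref{eqn:ring}, with the generators $x,\ba$ instead of $\ba,y,D^{-1}$. It consists of the power series over $\BZ_p$ which converge on some polydisc of radius $>1$. Let $\sA = \sA^\circ[1/p]$. Translations of $x$ by integer vectors preserve $\sA$, so \eqref{eqn:z} makes sense for words with coefficients in $\sA$. \\

\noindent The rings $\sA^\circ$ and $\sR^\circ$ are weak completions in the sense of Monsky--Washnitzer. In both rings, elements congruent to $1$ modulo $p$ are units, and (as $p$ is odd) $\exp$ and $\log$ are inverse bijections between multiples of $p$ and such elements. Since $D(y^p) \equiv D(y)^p$ modulo $p$, the substitution $y \mapsto y^p$ preserves $\sR^\circ$. \\

\begin{proposition}
\label{prop:overconvergent}

For any $g \in \sA^\circ$, the series $Z(g\xi_\prec)$ is an $\sR^\circ$-linear combination of the finitely many series $Z(x^m\xi_\prec)$ with $|m|<N_0$. \\

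\end{proposition}

\begin{proof} Write $g = \sum_k p^k g_k$ with $\deg g_k = O(k)$. Each coefficient of $Z(g\xi_\prec)$, of a given degree in $y$ and in $\hH$, is a finite linear combination of Taylor coefficients of $g$ at integer points. Hence $Z(g\xi_\prec) = \sum_k p^k Z(g_k\xi_\prec)$, and we may apply Proposition \ref{prop:reduction} to every summand.

\end{proof}

\subsection{}

The Taylor series of $\Gamma_p$ converges on the disc of valuation $> \frac 1p + \frac 1{p-1}$ (see \cite[Chapter 7]{R}). Since $p$ is odd, it follows that $\Gamma_p(p\ell) \in \sA$ for any integral linear form $\ell$. Moreover:
\begin{equation}
\label{eqn:gamma}
\Gamma_p(p\ell)\Gamma_p(-p\ell) = 1, \qquad \Gamma_p(p\ell+p) = - \Gamma_p(p\ell) \prod_{j=1}^{p-1} (p\ell+j)
\end{equation}
Consider the following symmetric unit of $\sA$, and the associated operator:
$$
\sG = \prod_{\ell} \left( \frac {\Gamma_p(p\ell)}{\Gamma_p(p\ell+p\hbar)} \right)^{\varepsilon_\ell}, \qquad \Theta f = \sG \cdot f(px,p\ba)
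$$
By the first formula in \eqref{eqn:gamma}, $\sG$ restricts to $\hG_p$ on $X$. As $r$ preserves degrees, any word $f$ satisfies:
\begin{equation}
\label{eqn:r theta}
r(\Theta f) = \hG_p \cdot \varphi(r(f))
\end{equation}

\begin{proposition}
\label{prop:frobenius}

Let $f$ be a polynomial word. For every $k \in \{0,\dots,p-1\}^n$, the expression $f_k = \Theta T_k f$ is a word with coefficient in $\sA$, and:
\begin{equation}
\label{eqn:frobenius}
\hG_p \cdot \varphi\left(Z(f)\right) = \sum_k y^k \cdot Z(f_k) \Big|_{y \mapsto y^p}
\end{equation}

\end{proposition}

\begin{proof} In Lemma \ref{lem:translate} for $d = k$, all the integers $j$ satisfy $0<|j|<p$. So $u(px,p\ba)$ is a unit of $\sA^\circ$. Since $\xi_{\prec_k}$ is homogeneous, the first statement follows. \\

\noindent Next, the second formula in \eqref{eqn:gamma} gives:
$$
\frac {(p\ell)_p}{(p\ell+p\hbar+1)_p} = \frac {\ell}{\ell+\hbar+1} \cdot \frac {\Gamma_p(p\ell+p)}{\Gamma_p(p\ell+p\hbar+p)} \cdot \frac {\Gamma_p(p\ell+p\hbar)}{\Gamma_p(p\ell)}
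$$
Taking the product over $\ell$, we obtain $\Theta T_{pd} = T_d \Theta$ when $d$ is a basis vector of $\BZ^n$, and therefore for all $d$. The right-hand side of \eqref{eqn:frobenius} thus equals:
$$
\sum_{k} \sum_{d \in \BZ^n} y^{pd+k} \, r(\Theta T_{pd+k} f) = \sum_{d \in \BZ^n} y^d \, r(\Theta T_d f)
$$
By \eqref{eqn:r theta}, this is the left-hand side.

\end{proof}

\section{The quantum connection}
\label{sec:connection}

\subsection{}

Given a second framing $\bw'$, with its own equivariant parameters, we have the stable envelope:
$$
\Stab : H_{\bw} \otimes H_{\bw'} \rightarrow H_{\bw+\bw'}
$$
normalized by the polarization $T^{1/2}$. We choose the chamber in which the fixed component $\CN_{0,\bw} \times \CN_{\bv,\bw'}$ has a closed attracting set. Let $\se_{\alpha,\nu}$ be a basis of the positive root spaces of the Maulik--Okounkov Lie algebra. Let $\sff_{\alpha,\nu}$ be the dual basis of the negative root spaces, multiplied by $\pm \hbar$ so that \eqref{eqn:c1} holds. These elements act on all the spaces $H_{\bw}$, where they change $\bv$ by $\alpha$ and $-\alpha$, respectively. \\

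\begin{theorem}
\label{thm:mo}

(\cite[Chapters 5 and 10]{MO}) We have:
\begin{align}
&\se_{\alpha,\nu} \circ \Stab = \Stab \circ \left( \se_{\alpha,\nu} \otimes 1 + 1 \otimes \se_{\alpha,\nu} \right) \label{eqn:primitive} \\
&c_\lambda \circ \Stab = \Stab \circ \Big( c_\lambda \otimes 1 + 1 \otimes c_\lambda + \sum_{\alpha,\nu} (\lambda \cdot \alpha) \sff_{\alpha,\nu} \otimes \se_{\alpha,\nu} \Big) \label{eqn:c1}
\end{align}
Put $C_\alpha = \sum_\nu \se_{\alpha,\nu}\sff_{\alpha,\nu}$ and define $n_\alpha \in \BQ$ by $C_\alpha(1) = n_\alpha \hbar$. Then quantum multiplication by $c_\lambda$ is:
\begin{equation}
\label{eqn:gw}
\sQ_\lambda(y) - \hbar \sum_\alpha (\lambda \cdot \alpha) n_\alpha \frac {y^\alpha}{1-y^\alpha}
\end{equation}
where $y^\alpha$ is the Novikov variable multiplied by $(-1)^{c_1(T^{1/2}) \cdot \alpha}$. \\

\end{theorem}

\noindent By \cite{BD,SV}, the positive half of the Maulik--Okounkov Yangian is the preprojective cohomological Hall algebra, compatibly with their faithful actions on $\bigoplus_{\bw} H_{\bw}$. By \cite{N3}, the localization of the latter algebra is $\CH$. We may thus regard $\se_{\alpha,\nu}$ as an element of $\CH$. The Lie algebra commutes with a simultaneous translation of the framing parameters and the $x_a$, so faithfulness gives:
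\begin{equation}
\label{eqn:invariant}
\se_{\alpha,\nu}(x-1) = \se_{\alpha,\nu}(x)
\end{equation}
In particular, the root vector $\se_i$ of a simple root is a constant polynomial in one variable. \\

\begin{proposition}
\label{prop:section}

There is a $\BK$-linear map $\sigma : H_{\bw} \rightarrow \CM$ such that $r \circ \sigma = \mathrm{Id}$, $\sigma(\vac) = \one$, and:
\begin{align}
&\sigma(\se_{\alpha,\nu} h) = \se_{\alpha,\nu} * \sigma(h) - \sigma(h) * \se_{\alpha,\nu} \label{eqn:sigma 1} \\
&\sigma(c_\lambda h) = x_\lambda \sigma(h) - \sum_{\alpha,\nu} (\lambda \cdot \alpha) \sigma(\sff_{\alpha,\nu} h) * \se_{\alpha,\nu} \label{eqn:sigma 2}
\end{align}

\end{proposition}

\begin{proof} Let $\infty'$ be the framing vertex for $\bw'$, and $\vac'$ the corresponding vacuum. For $F \in \CM$, we define:
$$
\jmath(F) = r\Big(F \cdot \prod_a \xi_{a\infty'} \Big) \in H_{\bw+\bw'}
$$
in the sense of \eqref{eqn:r}. Geometrically, we pull back the Hall product $F$ to the locus where the maps from the $V_i$ to the second framing vanish, push it forward, and restrict to the stable locus. The map $\jmath$ commutes with left multiplication by $\CH$, and sends $x_\lambda F$ to $c_\lambda \jmath(F)$. \\

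\noindent If $\jmath(F) = 0$ for all $\bw'$, then $F = 0$. To see this, take $\bw' = \bv$. Restrict $\iota_*\jmath(F)$ to the point of $Y$ at which the second framing maps isomorphically onto the $V_i$, and all other maps vanish. The result is a non-zero multiple of $F$, evaluated at the independent parameters of the second framing. \\

\noindent Call $h \in H_{\bw}$ \emph{good} if there exists $\sigma(h) \in \CM$, necessarily unique, such that:
\begin{equation}
\label{eqn:good}
\jmath(\sigma(h) * E) = \Stab(h \otimes E\vac') \qquad \text{for all } \bw' \text{ and all } E \in \CH
\end{equation}
The attracting set of $\CN_{0,\bw} \times \CN_{\bv,\bw'}$ is the closed subvariety where the maps out of the first framing vanish. Its stable envelope is the push-forward, which multiplies classes by $\prod_a \xi_{\infty a}$. Hence $\vac$ is good, with $\sigma(\vac) = \one$. \\

\noindent If $h$ is good, then \eqref{eqn:primitive} shows that $\se_{\alpha,\nu}h$ is good and satisfies \eqref{eqn:sigma 1}. If $h$ and all vectors of smaller dimension are good, then \eqref{eqn:c1} gives:
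$$
\Stab(c_\lambda h \otimes E\vac') = \jmath \Big( x_\lambda(\sigma(h)*E) - \sigma(h)*(x_\lambda E) - \sum_{\alpha,\nu} (\lambda \cdot \alpha) \sigma(\sff_{\alpha,\nu}h) * \se_{\alpha,\nu} * E \Big)
$$
Since $x_\lambda$ is a derivation, $c_\lambda h$ is good and satisfies \eqref{eqn:sigma 2}. The generators of $\CH$ act as iterated commutators of the $\se_i$ with the $c_\lambda$, and they generate $H_{\bw}$ from the vacuum. So by induction on $\bv$, every vector is good. Finally, \eqref{eqn:good} for $\bw' = 0$ and $E = 1$ says that $r(\sigma(h)) = h$.

\end{proof}

\begin{proposition}
\label{prop:solution}

We have $Z(\sigma(h)) = \Psi(y)h$ for all $h \in H \otimes \BK$. \\

\end{proposition}

\begin{proof} Formulas \eqref{eqn:trace}, \eqref{eqn:invariant} and \eqref{eqn:sigma 1} imply that:
$$
Z(\sigma(h) * \se_{\alpha,\nu}) = \frac {y^\alpha}{1-y^\alpha} Z(\sigma(\se_{\alpha,\nu}h))
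$$
Together with \eqref{eqn:derivative} and \eqref{eqn:sigma 2}, this gives $(c_\lambda - \partial_\lambda) Z(\sigma(h)) = Z(\sigma(\sQ_\lambda h))$. The constant term of $Z(\sigma(h))$ is $h$. These are the conditions \eqref{eqn:psi}, which have a unique solution because $\mathrm{ad}(c_\lambda)$ is topologically nilpotent.

\end{proof}

\begin{proposition}
\label{prop:rational}

For any $F \in \CM$ of dimension $\bv$, the series:
$$
\rho(F) = \Psi(y)^{-1} Z(F)
$$
lies in $H \otimes \BK[y,D^{-1}]$. \\

\end{proposition}

\begin{proof} Let $C$ be the $\BK[y,D^{-1}]$-module spanned by all the $Z(F)$, and let $C_0$ be the submodule spanned by the $Z(\sigma(h)) = \Psi h$. We must show that $C = C_0$. By Proposition \ref{prop:reduction}, $C$ is finitely generated. \\

\noindent By \eqref{eqn:sigma 1}--\eqref{eqn:sigma 2}, the subspace $\sigma(H_{\bw}) + \CM * \CH_{>0}$ is stable under left multiplication by the $\se_i$ and under multiplication by the $x_\lambda$. It contains $\one$, so it is the whole of $\CM$. Hence \eqref{eqn:trace} gives $C = C_0 + \sum_i y_iC$. By Nakayama's lemma, $C/C_0$ is annihilated by a polynomial in $y$ with constant term $1$. \\

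\noindent On the other hand, both $C$ and $C_0$ are stable under the operators $\partial_\lambda - c_\lambda$, by \eqref{eqn:derivative} and \eqref{eqn:psi}. So the annihilator of $C/C_0$ is stable under all $\partial_\lambda$, and therefore it contains each homogeneous term of any polynomial that it contains. In particular, it contains $1$.

\end{proof}

\noindent Combining Propositions \ref{prop:overconvergent} and \ref{prop:rational}, we obtain the following. \\

\begin{corollary}
\label{cor:rho}

There is a homogeneous polynomial $0 \neq \delta \in \BQ[\ba]$ such that $\delta \cdot \Psi^{-1}Z(f) \in H \otimes_{\BQ[\ba]} \sR$ for all words $f$ with coefficients in $\sA$. \\

\end{corollary}

\noindent We keep the notation $\rho(f) = \Psi^{-1}Z(f)$ for such words. \\

\begin{proof} \emph{of Theorem \ref{thm:1}:} Let $h \in H$. Choose a homogeneous $0 \neq \delta' \in \BQ[\ba]$ such that $\delta' \sigma(h) = \Sym f$, where $f$ is a sum of polynomial words. Then $Z(f) = \delta' \Psi h$ by Proposition \ref{prop:solution}. Applying $\Psi(y^p)^{-1}$ to \eqref{eqn:frobenius} gives:
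$$
\varphi(\delta') \cdot \sU(y) h = \sum_k y^k \cdot \rho(f_k) \Big|_{y \mapsto y^p}
$$
By Corollary \ref{cor:rho}, every matrix entry $U \in \BQ_p[[\ba,y]]$ of $\sU$ satisfies $\delta'' U \in \sR$, for some non-zero homogeneous $\delta''$. \\

\noindent We may scale $\delta''$ to be a primitive polynomial over $\BZ_p$. By Gauss' lemma, $\BZ_p[\ba]/(\delta'')$ is then torsion-free. So multiplication by $\delta''$ on $\BZ_p[\ba]$ has a homogeneous $\BZ_p$-linear left inverse $\pi$. Extend $\pi$ to power series, linearly in $y$. It does not increase degrees, hence it preserves $\sR$, and so $U = \pi(\delta'' U) \in \sR$. \\

\noindent It remains to invert the matrix of $\sU$. The trace of $C_\alpha$ is linear in $\ba$ for degree reasons, so $\log \det \Psi$ is linear in $\ba$ by \eqref{eqn:psi}. The function $\log \Gamma_p$ is odd by \eqref{eqn:gamma}, so $\log \det \hG_p$ is odd in $\ba$. Hence the product of $\det \sU$ with its image under $\ba \mapsto -\ba$ is a power of $p$, and $\det \sU$ is a unit of $\sR$.

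\end{proof}

\begin{remark}
\label{rem:scalar}

Replacing $\sQ_\lambda$ by \eqref{eqn:gw} multiplies $\sU$ by the scalar:
$$
\prod_\alpha \left( \frac {1-y^{p\alpha}}{(1-y^\alpha)^p} \right)^{n_\alpha \hbar}
$$
Each ratio lies in $1+p\sR^\circ$. So Theorem \ref{thm:1} also holds in the Gromov--Witten normalization, for all odd $p$ prime to the denominators of the finitely many $n_\alpha$. \\

\end{remark}

\section{Slope subalgebras and the quantum difference equation}
\label{sec:slope}

\subsection{}

Let $\BF = \BQ(q,t_e)$, and let $K_{\bw} = \bigoplus_{\bv} K_T(\CN_{\bv,\bw}) \otimes \BF$. Write $z_a = e^{x_a}$, $q = e^{\hbar}$ and $t_e = e^{\tau_e}$. Replacing every linear factor $L$ in \eqref{eqn:xi} by $1-e^{-L}$ produces functions $\tzeta_{ab}$ and $\tzeta_\prec$. A \textbf{multiplicative word} is a Laurent polynomial times $\tzeta_\prec$. The symmetrized multiplicative words span an algebra $\CA^+$ and an $\CA^+$-bimodule $M$. \\

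\noindent Let us multiply all of these elements by $\prod (1-z_a/(qz_b))$, the product being over $a \neq b$ of the same color. By \cite[Theorem 2.3]{N}, this identifies $\CA^+$ with the shuffle algebra of $Q$. It also identifies $M$ with the part of the shuffle algebra $\widetilde{\CA}^+$ of $\tQ$ in dimensions $(\bv,1)$, specialized at $z_\infty = 1$. \footnote{Our kernel has the factor $1-t_ex$ where \cite{N} has $1/t_e-x$. This twists the product by a bicharacter, and does not affect the statements or the proofs in \cite{N}.} \\

\noindent We will use the notation of \cite{N} for the double $\CA$, its coproduct $\Delta$, its Cartan elements $h_{\bk}$ and the slope subalgebras $(\CB_{\bm},\Delta_{\bm})$. Tildes will refer to $\tQ$. In our normalization, $h_{\bk}$ commutes with homogeneous elements up to powers of $q$. \\

\noindent By \cite{N2}, $M$ is the localized $K$-theory of the stack $\mu^{-1}(0)/G_{\bv}$. Restriction to the stable locus is a surjection $r_K : M \rightarrow K_{\bw}$, normalized as in \eqref{eqn:r}, which kills $M * \CA^+_{>0}$. The map $\ch_s$ sends $z_a, q, t_e$ to $s^{-x_a}, s^{-\hbar}, s^{-\tau_e}$. It is an isomorphism after extension of scalars, and Grothendieck--Riemann--Roch for $\iota$ gives $\ch_s \circ r_K = r \circ \ch_s$. Note also that $\ch_{s^p} = \varphi \circ \ch_s$. \\

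\subsection{}

Fix $1 \neq s \in 1+p^2\BZ_p$, and let $\theta_s(\ell) = \frac {s^\ell-1}{\ell \log s}$. \\

\begin{lemma}
\label{lem:gamma s}

There is an overconvergent series $\gamma_s(\ell) \in 1 + p\BZ_p[[\ell]]$ such that $\gamma_s(0) = 1$ and $\gamma_s(\ell+1) = \theta_s(\ell)\gamma_s(\ell)$. \\

\end{lemma}

\begin{proof} The coefficient of $\ell^k$ in $\theta_s$ has valuation $\geq 3k/2$. So the coefficient $b_k$ of $\ell^k$ in $\log \theta_s$ has valuation $\geq 3k/2 - \log_p k$. Let $S_k$ be the polynomial with $S_k(\ell+1)-S_k(\ell) = \ell^k$ and $S_k(0) = 0$. Expanding $\ell^k$ in falling factorials shows that the coefficients of $S_k$ have valuation $\geq -\log_p(k+1)$. Hence $b_kS_k$ has valuation $\geq k/2$ for all $k \geq 1$, and we may take $\gamma_s = \exp(\sum_k b_kS_k)$.

\end{proof}

\noindent We define the symmetric unit:
\begin{equation}
\label{eqn:upsilon}
\Upsilon_s = \prod_\ell \left( \frac {\gamma_s(\ell)}{\gamma_s(\ell+\hbar+1)} \right)^{\varepsilon_\ell} \in 1+p\sA^\circ
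\end{equation}
and use the same symbol for its restriction to $X$. The operator $\Upsilon_s^{-1}T_d\Upsilon_s$ is given by \eqref{eqn:t}, with every linear factor $L$ of $\phi_j$ replaced by $1-s^L$. Therefore, the last sentence of Lemma \ref{lem:translate} holds for this operator and multiplicative words. So if we set:
\begin{equation}
\label{eqn:z s}
Z_s(F) = \Upsilon_s^{-1} Z(\Upsilon_s \cdot \ch_s F)
\end{equation}
then $Z_s(F)$ has constant term $\ch_s(r_K(F))$, and:
\begin{align}
&Z_s(F*E) = y^{\bk} Z_s(E(sz)*F) \label{eqn:trace s} \\
&Z_s(z^\lambda F) = \ch_s(\CL_\lambda) \cdot Z_s(F) \Big|_{y \mapsto s^\lambda y} \label{eqn:shift s}
\end{align}
Here $E \in \CA^+$ has dimension $\bk$, while $z^\lambda = \prod_a z_a^{\lambda_{i_a}}$ and $\CL_\lambda = \bigotimes_i (\det V_i)^{\lambda_i}$. \\

\subsection{}

For $\bm \in \BQ^I$, put $\widetilde{\bm} = (\bm,-\bm \cdot \bv)$ and $\bn = (\bv,1)$. The \textbf{window} $W_{\bm} \subset M$ is, in dimension $\bv$, the graded piece $\widetilde{\CB}_{\widetilde{\bm}|\bn}$. It consists of those elements whose monomials have total degree in the interval:
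\begin{equation}
\label{eqn:window}
\Big[ \bm \cdot \bk - \langle \bn-\bk,\bk \rangle, \ \bm \cdot \bk + \langle \bk,\bn-\bk \rangle \Big]
\end{equation}
in any $\bk$ of the variables, for all $0 < \bk \leq \bv$. Here $\langle \bk, \bk' \rangle$ is the sum of $k_ik'_j$ over the edges $\overrightarrow{ij}$ of $\tQ$. We call $\bm$ \textbf{generic} if $\bm \cdot \bk \notin \BZ$ for all such $\bk$. \\

\begin{proposition}
\label{prop:span}

We have $M = W_{\bm} + M * \CA^+_{>0}$. Moreover, for any $F \in M$, the series $Z_s(F)$ is a linear combination of the $Z_s(G)$ with $G \in W_{\bm}$. The coefficients are polynomials over $\BF[s^{\pm 1}]$ in $y$ and in the inverses of elements $1-q^as^by^{\bk}$, where $a,b \in \BZ$ and $0 < \bk \leq \bv$. \\

\end{proposition}

\begin{proof} We regard $F$ as an element of $\widetilde{\CA}^+$ of vertical degree $0$, and use the induction on bad hinges in the proof of \cite[Proposition 3.14]{N}. If $F$ has no bad hinges, then $F \in W_{\bm}$. Otherwise, let $(\bk,e)$ be a maximal bad hinge. It is shown there that the corresponding component of $\Delta(F)$ is $\sum_t h_{\bk}F_{1,t} \otimes F_{2,t}$, where the $F_{2,t}$ lie in the slope subalgebra of the hinge, and the $F_{1,t}$ have strictly smaller slope. Put:
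$$
G = \sum_t F_{1,t} * F_{2,t}, \qquad G' = \sum_t F_{2,t} * F_{1,t}
$$
In both $\Delta(G)$ and $\Delta(G')$, the second tensor factors have at most the slope of the hinge. Equality requires the trivial term $F_{1,t} \otimes 1$ of $\Delta(F_{1,t})$. So all the bad hinges of $G$ and $G'$ are strictly smaller than $(\bk,e)$, except for $(\bk,e)$ itself. The components at $(\bk,e)$ are $\sum_t F_{1,t}h_{\bk} \otimes F_{2,t}$ and $\sum_t h_{\bk}F_{1,t} \otimes F_{2,t}$, respectively. Thus the induction hypothesis applies to $F-G'$, and to $G - q^aG'$ for a suitable $a \in \BZ$. \\

\noindent Exactly one of the two factors does not involve the vertex $\infty$. Let $\bk'$ be its dimension. Then one of $G$, $G'$ lies in $M*\CA^+_{>0}$, which proves the first statement. By \eqref{eqn:trace s}, one of $Z_s(G)$, $Z_s(G')$ is $s^by^{\bk'}$ times the other, for some $b \in \BZ$. We may therefore solve for $Z_s(G')$ in terms of $Z_s(G-q^aG')$, which proves the second statement.

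\end{proof}

\noindent For generic $\bm$, the map $r_K : W_{\bm} \rightarrow K_{\bw}$ is injective. This is the usual uniqueness property of windows and stable envelopes (\cite{AO,HLS}). Indeed, a non-zero class supported on the unstable locus restricts, on the center of some unstable stratum, to a non-zero multiple of a Koszul class whose width is the full length of \eqref{eqn:window}, and this does not fit in a generic window. \\

\noindent By Proposition \ref{prop:span}, we conclude that for generic $\bm$:
$$
W_{\bm} \cong M/(M*\CA^+_{>0}) \cong K_{\bw}
$$
We write $\sigma_{\bm} : K_{\bw} \rightarrow W_{\bm}$ for the inverse. The middle term is a direct summand of the module over $\widetilde{\CA}^+ \cdot \CA$ induced from the trivial $\CA$-module, specialized at $z_\infty = 1$. This is how we let $\CA$ act on $K_{\bw}$. We denote the generator of the trivial module by $|\varnothing\rangle$, so that $r_K(F) = F|\varnothing\rangle$. \\

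\subsection{}

Now let $\bm$ be arbitrary, and write $\CR'_{\bm} = \sum_t a_t \otimes b_t$, with $a_t \in \CB^+_{\bm}$ and $b_t \in \CB^-_{\bm}$. Define $J_{\bu} : \CB^+_{\bm} \rightarrow \End(K_{\bw})$ by $J_{\bu}(1) = 1$ and the recursion:
\begin{equation}
\label{eqn:abrr}
J_{\bu}(E) = \bu^{\bk} J_{\bu}(E_2) E_1 \qquad \text{for } E \in \CB_{\bm|\bk}
\end{equation}
where $\Delta_{\bm}(E) = E_1 \otimes E_2$ in Sweedler notation. This is a form of the equation of \cite{ABRR}. It has a unique solution, because $J_{\bu}(E)$ only appears on the right through the term $\bu^{\bk}J_{\bu}(E)h_{\bk}$. The \textbf{wall-crossing operator} is:
\begin{equation}
\label{eqn:b}
\mathbf{B}_{\bm}(\bu) = \sum_t J_{\bu}(a_t) b_t \in \End(K_{\bw})(\bu)
\end{equation}
Let $\sigma^\pm$ denote the sections for the generic slopes $\bm^\pm = \bm \pm (\epsilon,\dots,\epsilon)$, with $0 < \epsilon \ll 1$. \\

\begin{proposition}
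\label{prop:wall}

We have $Z_s \circ \sigma^+ = Z_s \circ \sigma^- \circ \mathbf{B}_{\bm}(s^{\bm}y)$. \\

\end{proposition}

\begin{proof} The space $W_{\bm}$, extended by the Cartan elements, is a Hopf bimodule over $\CB^{\geq}_{\bm}$. Its right coaction $F \mapsto F_{(0)} \otimes F_{(1)}$ is the part of $\Delta_{\widetilde{\bm}}(F)$ whose second factor does not involve $\infty$. The subspace $W_{\bm^-}$ is cut out by making the upper bounds in \eqref{eqn:window} strict, so it consists of the right coinvariants. Similarly, $W_{\bm^+}$ consists of those $F$ for which the only term of $\Delta_{\widetilde{\bm}}(F)$ whose first factor has no $\infty$ variable is $h_{\bn} \otimes F$. Below, $S$ denotes the antipode of $\CB^{\geq}_{\bm}$. \\

\noindent For $E \in \CB^{\geq}_{\bm}$, the adjoint action $F \mapsto E_1 F S(E_2)$ preserves right coinvariants, and it lifts the action of $E$ on $K_{\bw}$. Hence $E * \sigma^-(h) = \sigma^-(E_1h) * E_2$ for all $E \in \CB^+_{\bm}$. If $E \in \CB_{\bm|\bk}$, then $E(sz) = s^{\bm \cdot \bk}E$. So \eqref{eqn:trace s} becomes the recursion \eqref{eqn:abrr} with $\bu = s^{\bm}y$, and by induction on $\bk$:
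\begin{equation}
\label{eqn:j}
Z_s(\sigma^-(h)*E) = Z_s(\sigma^-(J_{\bu}(E)h))
\end{equation}
Now take $F = \sigma^+(h)$ and $b \in \CB^-_{\bm}$. By \cite[Proposition 3.10]{N}, the Drinfeld double relation:
$$
F_1b_1 \langle F_2,b_2 \rangle = b_2F_2 \langle F_1,b_1 \rangle
$$
holds in $\widetilde{\CA}$ for the slope coproduct. Apply it to $|\varnothing\rangle$. On both sides only $b_1 = 1$ survives, and we obtain $F_{(0)}|\varnothing\rangle \langle F_{(1)},b \rangle = bh$. In other words, the right coaction on $F$ is $\sum_t F^t \otimes a_t$, where $F^t|\varnothing\rangle = b_th$. \\

\noindent The map $P(G) = G_{(0)}S(G_{(1)})$ projects onto right coinvariants. It satisfies $P(G)|\varnothing\rangle = G|\varnothing\rangle$ and $F = P(F_{(0)})F_{(1)}$. Therefore:
$$
\sigma^+(h) = \sum_t \sigma^-(b_th) * a_t
$$
and the Proposition follows from \eqref{eqn:j}.

\end{proof}

\subsection{}

Fix a generic $\bm$. For $\lambda \in \BN^I$, let $\bm_1,\dots,\bm_N$ be the successive non-generic points on the segment from $\bm$ to $\bm+\lambda$. The \textbf{quantum difference equation} is:
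\begin{equation}
\label{eqn:qde}
\CL_\lambda \Psi_s(s^\lambda y) = \Psi_s(y) \sM_\lambda(y), \qquad \sM_\lambda(y) = \mathbf{B}_{\bm_1}(s^{\bm_1}y) \dots \mathbf{B}_{\bm_N}(s^{\bm_N}y) \CL_\lambda
\end{equation}
with $\Psi_s(0) = 1$. This is the equation of \cite{OS}, transposed and written in terms of slope subalgebras (see \cite{Z1,Z2} for the dictionary with wall subalgebras). We take \eqref{eqn:qde} as the definition. We do not compare its normalization of $y$ with the quasimap conventions of \cite{OS}, and nothing below depends on such a comparison. \\

\noindent The eigenvalues of $\CL_\lambda$ are monomials in $q$ and the $t_e$, and $s$ is not a root of unity. So \eqref{eqn:qde} has at most one solution. Since $\sigma_{\bm+\lambda}(\CL_\lambda h) = z^\lambda \sigma_{\bm}(h)$, formula \eqref{eqn:shift s} and Proposition \ref{prop:wall} show that the solution exists, and that:
\begin{equation}
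\label{eqn:psi s}
\ch_s \circ \Psi_s = Z_s \circ \sigma_{\bm}
\end{equation}
Finally, Koblitz's function $\Gamma_{p,s}$ (\cite{Ko}) interpolates the numbers:
$$
\Gamma_{p,s}(N) = (-1)^N \prod_{0<j<N, \ p \nmid j} \frac {1-s^j}{1-s}
$$
and we define the \textbf{Koblitz Gamma class} as:
\begin{equation}
\label{eqn:koblitz}
\hG_{p,s} = \prod_\ell \left( \frac {\Gamma_{p,s}(p\ell)}{\Gamma_{p,s}(p\ell+p\hbar)} \right)^{\varepsilon_\ell} \in \hH
\end{equation}

\begin{proof} \emph{of Theorem \ref{thm:2}:} By \eqref{eqn:z s} and \eqref{eqn:psi s}, formula \eqref{eqn:comparison} holds with:
$$
\sV_s(y)h = \rho\left( \Upsilon_s \cdot \ch_s \sigma_{\bm}(h) \right)
$$
The argument of $\rho$ is a linear combination of words with coefficients in $\sA$. So $\sV_s$ is a square matrix over $\sR_{\loc}$, by Corollary \ref{cor:rho}. To invert it, it suffices to show that it is surjective. \\

\noindent Let $C^\circ$ be the $\sR^\circ$-module spanned by the $Z(x^m\xi_\prec)$, for all orders $\prec$ and all $|m|<N_0$. For the multiplicative word $F = \prod_a (1-z_a^{-1})^{m_a} \tzeta_\prec$, we have:
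$$
\Upsilon_s \cdot \ch_s F \in \BQ_p^\times \cdot (x^m + p\sA^\circ) \xi_\prec
$$
By Proposition \ref{prop:overconvergent} and Nakayama's lemma, suitable scalar multiples of the series $Z(\Upsilon_s \cdot \ch_sF)$ also span $C^\circ$. Every element $\ch_s(1-q^as^by^{\bk})$ is congruent to $1-y^{\bk}$ modulo $p$, hence is a unit of $\sR^\circ$. So Proposition \ref{prop:span} places all these series in the image of $\Psi \sV_s$. But the $\sR_{\loc}$-span of $C^\circ$ contains $\Psi(H)$, by Propositions \ref{prop:reduction} and \ref{prop:solution}. Thus $\sV_s$ is surjective. \\

\noindent For the second statement, we use the identity:
$$
\Gamma_{p,s}(p\ell) = \Gamma_p(p\ell) \cdot \frac {\gamma_s(p\ell)}{\gamma_{s^p}(\ell)} \cdot \left( \frac {\log s}{s-1} \right)^{(p-1)\ell}
$$
For $\ell \in \BN$ it follows from $\theta_s(pj) = \theta_{s^p}(j)$, and so it holds as an identity of power series. It implies that $\hG_{p,s} = \kappa \cdot \hG_p \cdot \varphi(\Upsilon_s)/\Upsilon_{s^p}$, where $\kappa$ is a unit of $\sR$ which only depends on $\hbar$. Substituting \eqref{eqn:comparison} for both $s$ and $s^p$ into \eqref{eqn:u s}, and using $\ch_{s^p} = \varphi \circ \ch_s$, we obtain:
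$$
\sU_s(y) = \kappa \cdot \sV_{s^p}(y^p)^{-1} \circ \sU(y) \circ \sV_s(y)
$$
This is an invertible matrix over $\sR_{\loc}$, by Theorem \ref{thm:1} and the first statement.

\end{proof}

\begin{thebibliography}{XXXX}

\bibitem[AO]{AO} Aganagic M., Okounkov A., \emph{Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. 17 (2017).

\bibitem[AD]{AD} Andr\'e Y., Di Vizio L., \emph{$q$-difference equations and $p$-adic local monodromy}, Ast\'erisque 296 (2004).

\bibitem[ABRR]{ABRR} Arnaudon D., Buffenoir E., Ragoucy E., Roche P., \emph{Universal solutions of quantum dynamical Yang--Baxter equations}, Lett. Math. Phys. 44 (1998).

\bibitem[BPS]{BPS} Bai S., Pomerleano D., Seidel P., \emph{$p$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, preprint (2025).

\bibitem[BV]{BV} Beukers F., Vlasenko M., \emph{Frobenius structure and $p$-adic zeta values}, preprint (2023).

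\bibitem[BD]{BD} Botta T. M., Davison B., \emph{Okounkov's conjecture via BPS Lie algebras}, arXiv:2312.14008.

\bibitem[DKK]{DKK} Dinkins H., Karpov I., Krylov V., \emph{The quantum Hikita conjecture via quasimaps}, arXiv:2608.16746.

\bibitem[D]{D} Dwork B., \emph{Bessel functions as $p$-adic functions of the argument}, Duke Math. J. 41 (1974).

\bibitem[HLS]{HLS} Halpern-Leistner D., Sam S., \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[KMP]{KMP} Kamnitzer J., McBreen M., Proudfoot N., \emph{The quantum Hikita conjecture}, Adv. Math. 390 (2021).

\bibitem[Ke]{Ke} Kedlaya K., \emph{Frobenius structures on hypergeometric equations}, Contemp. Math. 779 (2022).

\bibitem[Ko]{Ko} Koblitz N., \emph{$q$-extension of the $p$-adic gamma function}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[KS]{KS} Koroteev P., Smirnov A., \emph{On the quantum $K$-theory of quiver varieties at roots of unity}, preprint (2024).

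\bibitem[MO]{MO} Maulik D., Okounkov A., \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[MN]{MN} McGerty K., Nevins T., \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).

\bibitem[N1]{N} Negu\cb t A., \emph{Shuffle algebras for quivers and $R$-matrices}, arXiv preprint (2021).

\bibitem[N2]{N2} Negu\cb t A., \emph{Shuffle algebras for quivers and wheel conditions}, J. Reine Angew. Math. 795 (2023).

\bibitem[N3]{N3} Negu\cb t A., \emph{Generators of the preprojective CoHA of a quiver}, Bull. Lond. Math. Soc. (2025).

\bibitem[OP]{OP} Okounkov A., Pandharipande R., \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).

\bibitem[OS]{OS} Okounkov A., Smirnov A., \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. 229 (2022).

\bibitem[PS]{PS} Postnikov A., Shapiro B., \emph{Trees, parking functions, syzygies, and deformations of monomial ideals}, Trans. Amer. Math. Soc. 356 (2004).

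\bibitem[Pu]{Pu} Pulita A., \emph{$p$-adic confluence of $q$-difference equations}, Compos. Math. 144 (2008).

\bibitem[R]{R} Robert A., \emph{A course in $p$-adic analysis}, Grad. Texts in Math. 198, Springer (2000).

\bibitem[SV]{SV} Schiffmann O., Vasserot E., \emph{Cohomological Hall algebras of quivers and Yangians}, arXiv:2312.15803.

\bibitem[S]{S} Smirnov A., \emph{Frobenius intertwiners for $q$-difference equations}, preprint (2024).

\bibitem[YZ]{YZ} Yang Y., Zhao G., \emph{The cohomological Hall algebra of a preprojective algebra}, Proc. Lond. Math. Soc. 116 (2018).

\bibitem[Z1]{Z1} Zhu T., \emph{Maulik--Okounkov quantum loop groups and Drinfeld double of preprojective $K$-theoretic Hall algebras}, arXiv:2511.02161.

\bibitem[Z2]{Z2} Zhu T., \emph{Quantum dynamical Weyl groups from quantum loop groups of arbitrary shuffle type}, arXiv:2606.14262.

\end{thebibliography}

\end{document}
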